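\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{teo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{rem}[lemma]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\vol}{\operatorname{vol}}

\title{On the cusp shapes of hyperbolic 3--manifolds}
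\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that points $\tau_1,\ldots,\tau_s$ of the upper half-plane are the cusp shapes of a connected orientable finite-volume hyperbolic $3$--manifold with exactly $s$ cusps if and only if they are algebraic numbers. The manifold can be chosen either without boundary or with compact non-empty geodesic boundary. In particular, every non-real number field is the cusp field of a one-cusped manifold. The result determines which first-order terms occur in Thurston's Dehn filling deformation, and which quadratic forms occur in the Neumann--Zagier volume formula.
\end{abstract}

\maketitle

Each cusp of an orientable finite-volume hyperbolic $3$--manifold carries a flat torus $\C/(\Z+\tau\Z)$, defined up to similarity, and $\tau$ is called the \emph{shape} of the cusp. Cusp shapes govern the deformations of the hyperbolic structure. By Thurston~\cite{Thu} and Neumann--Zagier~\cite{NZ}, the deformation space is smooth at the complete structure, and its tangent space is cut out by the equations $dv_j=\tau_j\,du_j$, where $u_j,v_j$ are the logarithmic holonomies of a basis of the $j^{\rm th}$ cusp. Frigerio~\cite{Fri} established the same picture for the consistency equations of a good geometric triangulation of a manifold with geodesic boundary, and Ge~\cite{Ge} has recently shown that such triangulations always exist. These results do not say which numbers $\tau_j$ actually appear.

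Rigidity forces cusp shapes to be algebraic~\cite{NR}. Nimershiem~\cite{Nim} proved that they are dense in the moduli space of the torus, and Dang and Purcell~\cite{DP} obtained density among one-cusped manifolds of tunnel number one. Arithmetic constructions realize the imaginary quadratic shapes exactly, with no control on the number of cusps (see McReynolds~\cite{McR}). To our knowledge it has not been known whether every algebraic shape occurs, even if arbitrarily many other cusps are allowed.

We show in Theorem~\ref{main:teo} that algebraicity is the only restriction: \emph{any algebraic numbers $\tau_1,\ldots,\tau_s$ in the upper half-plane are the shapes of the cusps of a connected oriented hyperbolic $3$--manifold of finite volume with exactly $s$ cusps.} This includes $s=1$, and holds both without boundary and with compact non-empty geodesic boundary.

Our manifolds are glued from compact parts of right-angled polyhedra of infinite volume, along the quasi-Fuchsian polygons which cut off their ends. Whether a collection of such pieces closes up is a linear condition, set up in Section~\ref{patterns:sec}. In Section~\ref{inverse:sec} we prove that each polyhedral piece in a suitable algebraic class has a complement. Averaging over an arithmetic quotient of higher rank gives a complement up to a small error. The error can be confined to a fixed finite-dimensional space, so convexity removes it. In Section~\ref{cusps:sec} we build a single orientable cusp of prescribed shape whose boundary is a combination of boundaries of polyhedral pieces. Two facts about Schottky groups are proved in the appendix.

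Several ideas come from earlier work. Extending a Kleinian group by reflections in small circles is due to Brooks~\cite{Bro}, whose method requires a deformation of the group. Neumann~\cite[Section~3]{Neu} proposed to realize number fields by means of $3$--manifolds transverse to a foliation of a higher-rank arithmetic quotient. The passage from Haar measure to a Schottky subgroup of a lattice is Bowen's~\cite{Bow}. Congruence subgroups keep planes apart as in Agol~\cite{Agol}. Merging cusps by regluing along totally geodesic hypersurfaces goes back to Adams~\cite{Ada1}; see also Kolpakov--Martelli~\cite{KM}.

\section{Patterns of discs and gluing conditions}\label{patterns:sec}

A \emph{disc} is a closed round disc in $\widehat\C=\partial\HH^3$, and M\"obius maps preserve the orientation. We set $\Delta_r=\{|z|\leqslant r\}$ and denote by $o$ the point at height $1$ above $0$ in the upper half-space.

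Let $E=(\Z/2)^6$ with basis $e_1,\ldots,e_6$, and let $\sgn\colon E\to\{\pm1\}$ be the character with $\sgn(e_j)=-1$ for all $j$. A \emph{colour} is an element of $E$ of sign $-1$. Until Section~\ref{cusps:sec} it only matters that there are finitely many colours, and at least three.

\subsection{Patterns and gaps}

\begin{defn}
A \emph{pattern} is a family of coloured discs, bounding a locally finite family of planes in $\HH^3$, such that any two discs either are disjoint or have orthogonal boundaries and different colours, and no three discs meet pairwise.
\end{defn}

Removing from $\HH^3$ the open half-spaces over the discs of a pattern $\calS$ leaves a convex right-angled polyhedron $Q(\calS)$. We call its facets \emph{mirrors}. They inherit the colours of the discs.

A \emph{face} of a finite non-empty pattern is the closure of a component of the complement of its discs, and the \emph{sides} of a face are the discs which meet it. A face together with its coloured sides is called a \emph{region}. A region is a face of an infinite pattern if its sides belong to the pattern and no other disc of the pattern meets it.

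A \emph{necklace} is a finite pattern whose intersection graph is a cycle. It has two faces $U$ and $U^*$, which we call \emph{gaps}, \emph{opposite} to each other. We write $Q(U)$ for the polyhedron of the necklace. The reflections in the circles of a necklace generate a convex cocompact quasi-Fuchsian reflection group (see eg~\cite{Mas}). The translates of $U$ and $U^*$ fill two Jordan domains $\Omega(U)$ and $\Omega(U^*)$, whose common boundary has zero area.

\begin{lemma}\label{nest:lem}
Let $U$ be a gap whose sides belong to a pattern $\calS$.
\begin{enumerate}
\item Any other disc $D$ of $\calS$ meets exactly one of $U,U^*$. If it meets $U$ then $\operatorname{int}D\subsetneq\Omega(U)$.
\item If $U'\subsetneq U$ is a gap with sides in $\calS$, then $\Omega(U')\subsetneq\Omega(U)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The sides of $U$ which meet $D$ are pairwise disjoint, so they cut disjoint half-planes out of $\operatorname{int}D\cong\HH^2$. What remains is connected, so it lies in one of the two gaps. Its images under the group generated by the reflections in those sides fill $\operatorname{int}D$. Since $D$ cannot meet two consecutive sides, it does not contain $U$. This gives (1).

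For (2), let $rw$ be a reduced word in the reflections in the sides of $U'$, where $r$ is the reflection in $\partial D$. We show by induction on length that $rw(\operatorname{int}U')\subset\Omega(U)$. If $D$ is a side of $U$, then $r$ preserves $\Omega(U)$. Otherwise $rw(\operatorname{int}U')\subset\operatorname{int}D\subset\Omega(U)$ by (1). Thus $\Omega(U')\subset\Omega(U)$. Some side $D$ of $U'$ is not a side of $U$. The domain $\Omega(U')$ is invariant under the reflection in $\partial D$, so it cannot contain $\operatorname{int}D$, and the inclusion is strict.
\end{proof}

\subsection{Walls and pieces}

Let $\omega_U(p)$ be the visual measure of $\Omega(U)$ seen from $p\in\HH^3$. This function is harmonic and invariant under the reflection group, and $\omega_U+\omega_{U^*}=1$. The \emph{end} and the \emph{wall} of $U$ are the subsets $\{\omega_U>1/2\}$ and $\{\omega_U=1/2\}$ of $Q(U)$.

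\begin{lemma}\label{wall:lem}
Walls are compact and connected. If a gap $U$ is a face of $\calS$, then $Q(\calS)$ and $Q(U)$ coincide near the closure of the end of $U$. If $\calS$ is not a necklace, the ends of distinct such faces have disjoint closures.
\end{lemma}

\begin{proof}
The ideal boundary of $Q(U)$ is $U\cup U^*$, and $\omega_U$ tends to $1$ on $U$ and to $0$ on $U^*$. So the wall is compact. By the maximum principle and invariance under reflections, $\omega_U$ has no local extremum in $Q(U)$. Hence the end is connected and its closure is $\{\omega_U\geqslant1/2\}$, and likewise for $U^*$. Two closed connected sets which cover a convex polyhedron have connected intersection, so the wall is connected.

A disc of $\calS$ which is not a side of $U$ meets $U^*$. By Lemma~\ref{nest:lem} we then have $\omega_U<1/2$ on its closed half-space. If $\calS$ is not a necklace, any other face $U'$ is properly contained in $U^*$, so $\omega_U+\omega_{U'}<1$ when $U'$ is a gap.
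\end{proof}

The \emph{type} of a gap is its class up to colour-preserving M\"obius maps.

\begin{defn}
Consider a possibly disconnected oriented hyperbolic manifold with coloured mirrors, locally modelled on the polyhedra $Q(\calS)$. A \emph{piece} is a compact subset $P$ of such a manifold whose frontier consists of finitely many disjoint copies of walls. We require that near each of them $P$ is identified, preserving orientation and colours, with the subset $\{\omega_U\leqslant1/2\}$ of a neighbourhood of the wall in some $Q(U)$. The wall is then said to have \emph{type} $U$.
\end{defn}

Let $A$ be the rational vector space generated by the types of gaps, with relations $U+U^*=0$. The \emph{boundary} $\partial P\in A$ of a piece is the sum of the types of its walls.

A finite pattern $\calP$ is \emph{polyhedral} if it is not a necklace and all its faces are gaps. Removing their ends from $Q(\calP)$ leaves a piece, the \emph{core} of $\calP$. Its boundary $\partial\calP$ is the sum of the faces of $\calP$.

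\begin{rem}\label{glue:rem}
Mirrors are eliminated by the usual colouring construction. The \emph{unfolding} of a piece $P$ is the quotient of $P\times E$ by $(p,y)\sim(p,y+c)$ for $p$ on a mirror of colour $c$. We orient $P\times\{y\}$ according to $\sgn(y)$. Away from its unfolded walls, the unfolding is an oriented hyperbolic manifold without boundary.

Two unfolded walls of opposite types can be glued, and the hyperbolic structure extends across them, because $\{\omega_U\leqslant1/2\}$ and $\{\omega_{U^*}\leqslant1/2\}$ fit together in $Q(U)$. No smoothness of the wall is needed. A collection of walls can be split into opposite pairs as soon as its sum in $A$ vanishes and every type occurs an even number of times.
\end{rem}

\subsection{Anisotropic circles}

From now on $k\subset\R$ is a number field having at least one non-real embedding. We set $K=k(i)$, denote by $\mathcal O$ the ring of integers of $K$, and put $\Gamma=\SL_2(\mathcal O)$. This group is dense in $\SL_2(\C)$. For the approximation theorems and the facts on arithmetic groups used below we refer to~\cite{PR}.

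Let $V$ be the $k$--vector space of Hermitian $2\times2$ matrices over $K$, with the quadratic form $q=-\det$ and its bilinear form $\langle\cdot,\cdot\rangle$. The determinant of $q$ is $-1$ up to squares. A vector $v\in V$ with $q(v)>0$ defines the circle $\{\xi^*v\xi=0\}$ in $\mathbb P^1(\C)$. Two such circles are orthogonal when $\langle v,w\rangle=0$, and disjoint when
\[
\theta(v,w)=\langle v,w\rangle^2-q(v)q(w)
\]
is positive.

We call the circle of $v$ \emph{anisotropic} if it misses $\mathbb P^1(K)$. This means that $q(v)$ is not a norm from $K$, which holds for instance if $q(v)$ has odd valuation at a prime inert in $K$. For the circle $|z-z_0|=r$ with $z_0\in K$ and $r^2\in k$ one can take $q(v)=r^2$. The set of anisotropic circles is invariant under $\PGL_2(K)$.

A \emph{chain} is a finite sequence of discs in which consecutive discs are orthogonal and all other pairs are disjoint.

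\begin{defn}
A non-empty $\Gamma$--invariant set $\calN$ of anisotropic circles is \emph{ample} if the following holds. Let $D,D'$ be disjoint discs bounded by circles of $\calN$. Let $\alpha$ be a smooth embedded arc from $\partial D$ to $\partial D'$, orthogonal to them and otherwise disjoint from $D\cup D'$. Then there are chains from $D$ to $D'$, with circles in $\calN$, whose intermediate discs lie in any prescribed neighbourhood of $\alpha$.
\end{defn}

\begin{lemma}\label{ample:lem}
The set of all anisotropic circles is ample.
\end{lemma}

\begin{proof}
Suppose first that $v,w\in V$ define disjoint circles and $\theta=\theta(v,w)$ is not a square in $k$. The plane $\{v,w\}^\perp$ has determinant $\theta$ up to squares. By Chebotarev's theorem there is an odd prime of $k$ at which $-\theta$ is a square and $-1$ is not. This prime is inert in $K$, and the plane is isotropic there, so it has local vectors on which $q$ has odd valuation. By weak approximation, anisotropic circles are dense among the circles orthogonal to both $v$ and $w$.

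We may assume $\alpha\subset\C$. Divide $\alpha$ into arcs of small length $\delta$, and centre a disc of radius $\delta/3$ at each interior division point. Between any two consecutive discs, including $D$ and $D'$, insert the smallest disc orthogonal to both. For small $\delta$ this gives a chain.

Now perturb the discs of radius $\delta/3$, one at a time, to discs defined by vectors $v\in V$. By weak approximation we can require that $q(v)$ has odd valuation at an inert prime. For each neighbour $w$ already chosen, we can also require that $\theta(v,w)$ is a non-square at a further prime, since $\theta(\cdot,w)$ is a quadratic form of rank $3$. By the first paragraph the inserted discs can then be replaced by nearby anisotropic ones.
\end{proof}

\subsection{Subdivisions}\label{subdiv:subsec}

Let $\calN$ be ample and let $U$ be a region with circles in $\calN$. A \emph{subdivision} of $U$ is an enlargement of the pattern of its sides by finitely many discs with circles in $\calN$, each of which meets $U$ and meets at most one side of $U$.

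Such a disc either lies in $U$, or is the union of a half-disc in $U$ and its reflection in a side. In the second case, a disc which is disjoint from or orthogonal to that side meets it only if it meets the half-disc. Therefore different faces of a pattern can be subdivided independently, the result is a pattern, and an iterated subdivision is a subdivision.

We can \emph{draw} in $U$ any finite graph which meets $\partial U$ only in univalent vertices away from the corners. To do so, add a vertex inside each edge, replace the interior vertices by small discs of $\calN$ and the edges by thin chains, and colour the new discs. Consider a fine cell decomposition of $U$ whose closed $2$--cells are topological discs, each meeting $\partial U$ in at most one arc, with at most one corner. Drawing its interior edges produces a subdivision of $U$ into gaps.

Let $\calR(\calN)\subset A$ be the span of the boundaries of polyhedral patterns with circles in $\calN$. Define the \emph{class} $[U]\in A/\calR(\calN)$ as the sum of the gaps in a subdivision of $U$ into gaps.

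\begin{lemma}\label{class:lem}
The class $[U]$ is well-defined, additive under subdivision, and invariant under M\"obius maps preserving $\calN$. The classes of the faces of a finite non-empty pattern with circles in $\calN$ sum to zero.
\end{lemma}

\begin{proof}
Subdividing all faces of a finite pattern into gaps gives a polyhedral pattern or a necklace, so the sum of all these gaps lies in $\calR(\calN)$. Changing the subdivision of just one face shows that its class is well-defined. The other assertions follow.
\end{proof}

\section{Complements of polyhedral pieces}\label{inverse:sec}

The aim of this section is the following result.

\begin{teo}\label{inverse:teo}
Let $\calP$ be a polyhedral pattern with anisotropic circles. Then there is a piece with boundary $-n\,\partial\calP$ for some integer $n\geqslant1$.
\end{teo}

\subsection{Approximating M\"obius maps by elements of $\Gamma$}

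The group $\Gamma$ is a lattice in $G=\SL_2(K\otimes_\Q\R)$, which is a product of $[k:\Q]$ copies of $\SL_2(\C)$ indexed by the infinite places $\sigma$ of $K$. We write $G=G_1\times G'$ and $g=(g_1,g')$, where $G_1$ corresponds to the inclusion $K\subset\C$. Similarly $V\otimes_\Q\R=V_1\oplus V'$, and the integral vectors form a lattice $V(\mathcal O)$. Elements of $G$ act on $\HH^3$ and $\widehat\C$ through $G_1$. For a fixed value of $q(v)>0$, bounding $v_1$ amounts to bounding the distance from $o$ to the plane of $v$.

For $\xi\in\mathcal O^2\setminus\{0\}$ set
\[
H(g,\xi)=\prod_\sigma\|g_\sigma^{-1}\xi_\sigma\|,\qquad m(g)=\min_\xi H(g,\xi).
\]
We use three facts.
\begin{itemize}
\item[(H1)] If $\xi,\xi'$ are not proportional then $H(g,\xi)H(g,\xi')\geqslant1$, because $\det(\xi,\xi')$ is a non-zero algebraic integer. So at most one line of $K^2$ contains vectors with $H(g,\xi)<1$.
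\item[(H2)] For $c>0$ the set $\{m\geqslant c\}$ is compact modulo $\Gamma$, by Mahler's criterion.
\item[(H3)] If $v\in V(\mathcal O)$ is anisotropic, a bound on $g^{-1}v$ gives a positive lower bound on $m(g)$. Indeed $\xi^*v\xi$ is a non-zero integer of $k$, and its norm is at most a constant times $H(g,\xi)^2$ in absolute value.
\end{itemize}

\begin{lemma}\label{label:lem}
For every $\varepsilon>0$ there is a $\Gamma$--equivariant Borel map $\ell_\varepsilon\colon G\to\Gamma$ such that:
\begin{enumerate}
\item $(g^{-1}\ell_\varepsilon(g))_1$ is $\varepsilon$--close to the identity;
\item $g^{-1}\ell_\varepsilon(g)$ is bounded on $\{m\geqslant c\}$ for each $c>0$;
\item for fixed $\varepsilon,\varepsilon'$, the element $\ell_\varepsilon(g)^{-1}\ell_{\varepsilon'}(gh)$ takes finitely many values as $g$ ranges over $G$ and $h$ over a compact subset of $G_1$.
\end{enumerate}
\end{lemma}

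\begin{proof}
By (H2) and the density of $\Gamma$ in $G_1$, we can define $\ell_\varepsilon$ equivariantly on $\{m\geqslant1/2\}$ so that (1) holds and $g^{-1}\ell_\varepsilon(g)$ is bounded. Put $a(g)=1$ on this set.

Fix a factor $G_\sigma$ of $G'$. Suppose that $m(g)=H(g,\xi)<1/2$. Let $a(g)\in G_\sigma$ be the positive Hermitian matrix having $g_\sigma^{-1}\xi_\sigma$ as an eigenvector with eigenvalue $2m(g)$. By (H1) it is well-defined and $m(ga(g))=1/2$. We set $\ell_\varepsilon(g)=\ell_\varepsilon(ga(g))$. Then (1) and (2) hold.

Right multiplication by $h$ changes every $H(g,\xi)$ by a bounded factor. If $m(g)$ is small, then $g$ and $gh$ have the same minimizing line. In this case $a(g)$ and $a(gh)$ have the same eigenvectors and comparable eigenvalues. If $m(g)$ is not small, both matrices are bounded. In either case $a(g)^{-1}ha(gh)$ is bounded, and (3) follows because $\Gamma$ is discrete in $G$.
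\end{proof}

We fix $\varepsilon_0$ so that elements $\varepsilon_0$--close to the identity move the points of $\Delta_{10}$ by less than $10^{-3}$, and we write $\ell=\ell_{\varepsilon_0}$. A \emph{$\delta$--frame} is an element $h\in G_1$ acting as $z\mapsto z_h+\delta uz$ with $|u|=1$.

\begin{lemma}\label{fine:lem}
Let $x\colon\C\to G'$ be continuous and $Y\subset\C$ compact. If $\delta$ is small enough, to each $\delta$--frame $h$ with $z_h\in Y$ we can assign $\gamma(h)\in\Gamma$ so that:
\begin{enumerate}
\item $h^{-1}\gamma(h)_1$ is $\varepsilon_0$--close to the identity;
\item if $|z_h-z_{\tilde h}|\leqslant3\delta$, then $\gamma(h)^{-1}\gamma(\tilde h)$ lies in a finite set $T_0$;
\item if $v\in V(\mathcal O)$ is anisotropic and $(h,x(z_h))^{-1}v$ lies in a given bounded set, then $\gamma(h)^{-1}v$ lies in a finite set depending only on that bounded set.
\end{enumerate}
The finite sets in (2) and (3) do not depend on $x$, $Y$ or $\delta$.
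\end{lemma}

\begin{proof}
Set $g(h)=(h,x(z_h))$. For small $\delta$ and $h,\tilde h$ as in (2), the element $g(h)^{-1}g(\tilde h)$ lies in a compact set independent of $x$ and $Y$. So it changes $H$ by at most a fixed factor $C\geqslant1$. Call $h$ \emph{deep} if $H(g(h),\xi)<1/C$ for some $\xi=(\xi^1,\xi^2)$. By (H1) the point $\zeta=\xi^1/\xi^2$ is determined by $h$, and two deep frames as in (2) have the same $\zeta$.

We have $\|h^{-1}\xi\|\geqslant\delta^{-1/2}|\xi^1-z_h\xi^2|$, and $x$ is bounded on $Y$. So there is $c=c(x,Y)>0$ such that $H(g(h),\xi)$ is at least $c\,\delta^{-1/2}$ when $\xi^2=0$, and at least $c\,\delta^{-1/2}|\zeta-z_h|$ otherwise. Hence $\zeta-z_h$ tends to $0$ with $\delta$, uniformly over deep frames.

Let $\hat g(h)=(h,x(\zeta))$ if $h$ is deep and $\hat g(h)=g(h)$ otherwise. For small $\delta$ the element $g(h)^{-1}\hat g(h)$ is close to the identity. Put $\gamma(h)=\ell(\hat g(h))$. Then (1) is clear. If $h$ and $\tilde h$ are both deep, (2) follows from Lemma~\ref{label:lem}(3). Otherwise $m\geqslant C^{-2}$ at both $g(h)$ and $g(\tilde h)$, and (2) follows from Lemma~\ref{label:lem}(2). The latter together with (H3) gives (3).
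\end{proof}

\subsection{Finitely many orbits of circles}

\begin{prop}\label{finite:prop}
Every finite set of anisotropic circles is contained in an ample set which is a finite union of $\Gamma$--orbits.
\end{prop}

\begin{proof}
Fix a disc $D_0$ centred at $0$, of radius close to $1/10$, whose circle is anisotropic and defined by $v_0\in V(\mathcal O)$. Call the circles in its $\Gamma$--orbit \emph{standard}.

Let $D,D',\alpha$ be as in the definition of ampleness, with $\alpha\subset\C$, and suppose that the circles of $D,D'$ are standard. Choose a continuous $x\colon\C\to G'$ which equals $\gamma'$ near an endpoint of $\alpha$, where $\gamma v_0$ defines the circle at that endpoint. Divide $\alpha$ into arcs of small length $\delta$. Let $h_1,\ldots,h_n$ be the $\delta$--frames at the interior division points with $u$ tangent to $\alpha$, and consider the sequence
\[
D,\ \gamma(h_1)D_0,\ \ldots,\ \gamma(h_n)D_0,\ D'.
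\]
Apply $\gamma(h_j)^{-1}$ to a consecutive pair containing $\gamma(h_j)D_0$. By Lemma~\ref{fine:lem} the resulting pair of disjoint discs belongs to a finite list independent of $D,D',\alpha$. For each pair in the list, use Lemma~\ref{ample:lem} to fix an anisotropic chain within distance $1/100$ of the shortest segment joining the two discs. Inserting the images of these chains turns the sequence into a chain within distance $O(\delta)$ of $\alpha$.

Also fix an anisotropic chain from each of the given circles to a standard one. Let $\calN$ be the union of the orbits of all circles in the finitely many chains we have fixed. Every circle of $\calN$ is linked to a standard circle by a sequence of consecutively orthogonal circles of $\calN$.

The group $\mathrm{SU}(v)$ is simply connected and almost simple over $k$, and it is non-compact at a complex place of $k$. By strong approximation, the stabilizer of $v$ in $\Gamma$ is dense in $\mathrm{SU}(v_1)\cong\SL_2(\R)$. The latter group is transitive on the circles orthogonal to $v$.

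Now let the circles of $D,D'$ be arbitrary elements of $\calN$. Move the sequence which links $\partial D$ to a standard circle by the stabilizer of $\partial D$, so that its second circle bounds a small disc containing the endpoint of $\alpha$. Using the stabilizer of the second circle, make the third bound a much smaller disc containing the point where $\alpha$ leaves the previous one, and so on. Do the same at $D'$. After a small adjustment of $\alpha$ we are in the standard case.
\end{proof}

Until the end of the proof of Theorem~\ref{inverse:teo} we fix such a set $\calN$ containing the circles of the given pattern. All discs are bounded by circles of $\calN$, and these are represented by vectors in finitely many $\Gamma$--orbits of $V(\mathcal O)$.

\subsection{Finitely many types of gaps}

\begin{lemma}\label{greedy:lem}
For finite sets $T\subset\Gamma$ and $\calC\subset\calN$ there are a finite set of gaps $F(T,\calC)$, with circles in $\calN$, and a constant $C(T,\calC)$ with the following property.

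Let $\Psi<\Gamma$ preserve a pattern $\calS$ and an open set $\Omega\subset\widehat\C$. Let $Y$ be the complement in $\Omega$ of the interiors of the discs of $\calS$. Let $\calA\subset\Gamma$ be a union of $M$ left $\Psi$--orbits, and call the discs $\gamma\Delta_1$ with $\gamma\in\calA$ \emph{charts}. Suppose that:
\begin{enumerate}
\item each chart lies in $\Omega$ and misses its non-trivial $\Psi$--translates, and the discs $\gamma\Delta_{1/2}$ cover $Y$;
\item $\gamma^{-1}\tilde\gamma\in T$ whenever the charts $\gamma\Delta_1$ and $\tilde\gamma\Delta_1$ meet;
\item every circle of $\calS$ which meets the chart $\gamma\Delta_1$ belongs to $\gamma\calC$.
\end{enumerate}
Then $\calS$ can be enlarged $\Psi$--equivariantly, by discs which meet $Y$ and meet at most one disc of $\calS$ each, so that what remains of $Y$ consists of at most $C(T,\calC)M$ orbits of gaps. Each of these gaps is a $\Gamma$--translate of one in $F(T,\calC)$ and has a new disc among its sides.
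\end{lemma}

\begin{proof}
Discard the charts which miss $Y$. By (1) and (2) we can split $\calA$ into $|T|+1$ invariant families, each consisting of pairwise disjoint charts.

For every finite pattern, fix an enlargement by discs in $\operatorname{int}\Delta_1$ such that every face meeting $\Delta_{1/2}$ lies in $\operatorname{int}\Delta_1$. One obtains it by drawing the part of a generic circle close to $\partial\Delta_{3/4}$ which lies outside the discs of the pattern. Treat the families in turn. In each chart $\gamma\Delta_1$ of the current family, apply this rule in the coordinate $\gamma^{-1}$ to the discs which meet the chart at that moment.

By (2), (3) and induction, at each stage the discs meeting $\gamma\Delta_1$ belong to the image under $\gamma$ of a finite set depending only on $T$ and $\calC$. At the end, every remaining component of $Y$ meets some $\gamma\Delta_{1/2}$, so it lies in that chart. Hence these components are translates of finitely many regions, and each chart contains a bounded number of them. It remains to fix a subdivision of each of these regions into gaps, as in Subsection~\ref{subdiv:subsec}.
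\end{proof}

\begin{prop}\label{standard:prop}
There is a finite set $F$ of types, depending only on $\calN$, such that every gap with circles in $\calN$ has a subdivision into gaps with types in $F$.
\end{prop}

\begin{proof}
The vectors $v$ representing $\calN$ give finitely many orbits $G'v'$. Orthogonal pairs $(v,w)$ of such vectors have finitely many Gram matrices, so by Witt's theorem the pairs $(v',w')$ also lie in finitely many $G'$--orbits. We can therefore choose a compact path-connected set $\Lambda(v)$ in each orbit $G'v'$ with the following property: for every orthogonal pair there is $x\in G'$ with $x^{-1}v'\in\Lambda(v)$ and $x^{-1}w'\in\Lambda(w)$. The stabilizer of $v'$ in $G'$ is a product of groups $\mathrm{SU}(2)$, $\mathrm{SU}(1,1)$ and $\SL_2(\C)$, so it is connected. Hence $\{x:x^{-1}v'\in\Lambda(v)\}$ is path-connected.

Let $U$ be a gap. After applying an element of $\Gamma$, we may assume that $\infty$ is interior to a side of $U$ and lies on none of the circles. There is a continuous map $x\colon\C\to G'$ such that $x(z)^{-1}v'\in\Lambda(v)$ whenever $z$ lies on the circle $v$ of a side of $U$. We define it first at the intersection points of the circles and then along the arcs between them. It extends to the rest because $G'$ is simply connected.

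For small $\delta$, take the $\delta$--frames with $u=1$ and $z_h\in\frac{\delta}{4}\Z[i]$ within distance $\delta$ of $U\cup U^*$. If the circle $v$ of a side meets $\gamma(h)\Delta_1$, then $(h,x(z_h))^{-1}v$ lies in a bounded set independent of $U$. By Lemma~\ref{fine:lem}, the elements $\gamma(h)$ satisfy the hypotheses of Lemma~\ref{greedy:lem} for the necklace of $U$, with $\Psi$ trivial, $\Omega=\C$, $T=T_0$, and $\calC$ independent of $U$. The new discs which meet $U$ form the required subdivision.
\end{proof}

Since $F$ depends only on $\calN$, the following approximate statement will be enough to prove Theorem~\ref{inverse:teo}.

\begin{prop}\label{approx:prop}
Let $\calP$ be any polyhedral pattern with circles in $\calN$ and let $\eta>0$. There is a piece with boundary $\beta-N\,\partial\calP$, where $N\geqslant1$, $\beta\in\calR(\calN)$, and $\beta$ is a sum of at most $\eta N$ elements of $F$.
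\end{prop}

The proof takes the next three subsections.

\subsection{Scattering copies of a pattern}

Let $v_1,\ldots,v_r\in V(\mathcal O)$ now denote the vectors defining the circles of $\calP$. Choose a ball $B$ of radius $\rho$ about $o$ whose interior contains the core of $\calP$ and meets every mirror of $Q(\calP)$. Fix a compact neighbourhood $W$ of the identity in $G'$. Let $\Gamma(n)$ be the principal congruence subgroup of level $n$, and for $g\in G$ set
\[
\Gamma_g=\{\gamma\in\Gamma(n):\ (g^{-1}\gamma)'\in W\}.
\]

\begin{lemma}\label{scatter:lem}
If $n$ is large enough, the following hold for all $g$ and all distinct $\gamma,\tilde\gamma\in\Gamma_g$.
\begin{enumerate}
\item The balls $\gamma B$ and $\tilde\gamma B$ are disjoint.
\item If the circles $\gamma v_i$ and $\tilde\gamma v_j$ meet, then either they coincide and $i=j$, or they are orthogonal and $\langle v_i,v_j\rangle=0$.
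\item If the plane of $\tilde\gamma v_j$ meets $\gamma B$, then $\tilde\gamma v_j=\gamma v_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $t=\gamma^{-1}\tilde\gamma$. The entries of $t-1$ and the numbers $2\langle v_i,tv_j\rangle-2\langle v_i,v_j\rangle$ belong to $n\mathcal O$. At the places of $G'$ they are bounded independently of $n$. So each of them either vanishes or has absolute value in $\C$ as large as we like. This gives (1).

In (2) we must therefore have $\langle v_i,tv_j\rangle=\langle v_i,v_j\rangle$, which settles the case $i\neq j$. In the remaining case, and in (3), we get $\langle v_j,tv_j\rangle=q(v_j)$. Then $u=tv_j-v_j$ satisfies $q(u)=\langle u,v_j\rangle=0$. If $u$ were non-zero, its kernel would be a point of $\mathbb P^1(K)$ on the circle of $v_j$, which is anisotropic. So $u=0$.
\end{proof}

We fix such an $n$. By Proposition~\ref{thick:prop} there are a Schottky group $\Phi<G_1$, with domain of discontinuity $\Omega$ and convex hull of the limit set $\calK$, and elements $h_1,\ldots,h_M\in G_1$ such that $M/\vol(\calK/\Phi)$ is arbitrarily small and:
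\begin{itemize}
\item[(S1)] the discs $\varphi h_j\Delta_{1/3}$, $\varphi\in\Phi$, cover $\Omega$, and $h_j\Delta_2\subset\Omega$;
\item[(S2)] if $h_i\Delta_{3/2}$ meets $\varphi h_j\Delta_{3/2}$, then $h_i^{-1}\varphi h_j$ lies in a universal compact set;
\item[(S3)] a plane within distance $\rho$ of $\calK$ whose circle meets $h_j\Delta_{3/2}$ passes at a distance from $h_jo$ bounded in terms of $\rho$ alone.
\end{itemize}
Let $S$ be a free basis of $\Phi$ pairing the disjoint Jordan curves which bound a fundamental domain $\Pi\subset\Omega$. Let $\Pi^+\subset\Omega$ be a compact neighbourhood of $\Pi$, and let $\calK_0$ be a bounded Borel set of representatives for the action of $\Phi$ on $\calK$.

Given $g\in G$, consider the \emph{copies} $g_1^{-1}\gamma\calP$ with $\gamma\in\Gamma_g$. Each has a ball $g_1^{-1}\gamma B$ and a centre $g_1^{-1}\gamma o$. A copy is \emph{marked} if its centre lies in $\calK_0$. A circle of a copy is \emph{active} if its plane is within distance $\rho$ of $\calK$. All circles of a marked copy are active. By Lemma~\ref{scatter:lem}(2), active circles have well-defined colours, those which meet are orthogonal and differently coloured, and no three meet pairwise. Replacing $g$ by $g\varphi$ with $\varphi\in\Phi$ moves the copies and the active circles by $\varphi^{-1}$.

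The group $\Phi$ acts on the right on $\Gamma(n)\backslash G$ and preserves the Haar probability measure. Unfolding the integral shows that the mean number of marked copies is $\kappa\vol(\calK/\Phi)$, where $\kappa>0$ does not depend on $\Phi$.

Let $\lambda=\ell_\varepsilon$, with $\varepsilon$ to be chosen. The \emph{state} of $g$ consists of:
\begin{itemize}
\item the elements $\lambda(g)^{-1}\lambda(ga)$ for $a\in S^{\pm1}$;
\item the elements $\lambda(g)^{-1}\ell(gh_j)$ for $j=1,\ldots,M$;
\item the coloured circles $\lambda(g)^{-1}\gamma v_i$ corresponding to the active circles which meet $\Pi^+$;
\item the elements $\lambda(g)^{-1}\gamma$ corresponding to the marked copies.
\end{itemize}
The state is a Borel function on $\Gamma(n)\backslash G$, and it takes finitely many values. For the first two items this is Lemma~\ref{label:lem}(3). In the last two, $g^{-1}\gamma v_i$ or $g^{-1}\gamma$ is bounded. So $m(g)$ is bounded below, and Lemma~\ref{label:lem}(2) applies.

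\subsection{A periodic configuration}

We choose first a large integer $R$, depending on $\Phi$ and $\calP$, and then a small $\varepsilon$. Proposition~\ref{periodic:prop} gives a finite right $\Phi$--set $Z$ whose points carry states, with three properties. For each $z\in Z$ there is $g$ such that $z\psi$ and $g\psi$ have the same state for all $\psi$ of word length $|\psi|\leqslant R$. No such $\psi\neq1$ fixes $z$. Finally, the total number $N$ of marked copies in the states of the points of $Z$ satisfies
\begin{equation}\label{count:eq}
N\geqslant\tfrac12\,\kappa\,|Z|\vol(\calK/\Phi).
\end{equation}
We can keep just one orbit of $Z$ satisfying \eqref{count:eq}, so we assume $Z=z_0\Phi$.

Define $\lambda_\varphi\in\Gamma$ for $\varphi\in\Phi$ by setting $\lambda_1=1$ and reading $\lambda_\varphi^{-1}\lambda_{\varphi a}$ in the state of $z_0\varphi$. If $\varphi_0$ fixes $z_0$ then $\lambda_{\varphi_0\varphi}=\lambda_{\varphi_0}\lambda_\varphi$. So these $\lambda_{\varphi_0}$ form a subgroup $\Psi$ of $\Gamma$.

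To the edge $(\varphi,\varphi a)$ of the Cayley tree, with $a\in S$, we attach the Jordan curve $\lambda_\varphi(\Pi\cap a\Pi)$. Since $\lambda_\varphi^{-1}\lambda_{\varphi a}$ is close to $a$ in $G_1$, the curves attached to the edges at $\varphi$ bound a \emph{tile} $\Pi_\varphi$ with $\lambda_\varphi^{-1}\Pi_\varphi$ close to $\Pi$. Adjacent tiles lie on opposite sides of their common curve. Hence $\Psi$ is a Schottky group, and its domain of discontinuity $\Omega'$ is the union of the tiles.

Applying $\lambda_\varphi$ to the last three items of the state of $z_0\varphi$, we get charts, circles and copies of $\calP$, which we say are \emph{recorded at $\varphi$}. Let $\mathcal L$ be the family of circles which are recorded at some $\varphi$ and meet $\Pi_\varphi$. All these data are $\Psi$--invariant.

They have the following \emph{local model} at each $\varphi$. Let $g$ correspond to $z_0\varphi$ as above, and let $|\psi|\leqslant R$. The M\"obius map $\lambda_\varphi\lambda(g)^{-1}g_1$ carries the discs $g_1^{-1}\ell(g\psi h_j)\Delta_1$, the active circles meeting $\psi\Pi^+$, and the copies centred in $\psi\calK_0$ exactly onto the objects recorded at $\varphi\psi$. In the model, $\Pi_{\varphi\psi}$ is as close to $\psi\Pi$ as we wish if $\varepsilon$ is small, and in particular it lies in $\psi\Pi^+$. The complement of these tiles consists of Jordan domains which are as small as we wish if $R$ is large.

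\begin{lemma}\label{periodic:lem}
For suitable $R$ and $\varepsilon$ the following hold.
\begin{enumerate}
\item The planes of $\mathcal L$ are locally finite in $\HH^3\cup\Omega'$. Its circles have well-defined colours, those which meet are orthogonal and differently coloured, and no three meet pairwise.
\item The circles of each recorded copy belong to $\mathcal L$, and no other plane of $\mathcal L$ meets its ball. The balls of the recorded copies are pairwise disjoint.
\item The recorded charts lie in $\Omega'$ and miss their $\Psi$--translates, and the corresponding images of $\Delta_{1/2}$ cover $\Omega'$. They satisfy conditions (2) and (3) of Lemma~\ref{greedy:lem}, with respect to all circles of $\mathcal L$, for finite sets $T$ and $\calC$ independent of $\Phi$.
\end{enumerate}
\end{lemma}

\begin{proof}
The tiles met by a circle form a subtree of the Cayley tree. The local model shows that a circle recorded at one vertex is recorded at every adjacent vertex whose tile it meets. So a circle of $\mathcal L$ is recorded, with the same colour, at every tile it meets. This implies local finiteness, since a circle which is not small meets one of finitely many tiles. Two circles with disjoint subtrees are separated by a Jordan curve. So two or three circles which meet pairwise meet a common tile, and the rest of (1) can be checked in one local model.

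In the model at $\varphi$, the ball of a copy recorded at $\varphi$ lies in a compact set independent of $R$ and $\varepsilon$. The circle of a plane meeting this ball is therefore not small, and it meets a tile $\Pi_{\varphi\psi}$ with $|\psi|\leqslant R$. Thus the circles of the copy belong to $\mathcal L$, and Lemma~\ref{scatter:lem}(3) excludes all other planes. Suppose the ball meets that of a copy recorded at $\tilde\varphi$. Then $\lambda_\varphi^{-1}\lambda_{\tilde\varphi}$ is bounded in $G_1$ independently of $R$ and $\varepsilon$. So $\Pi_{\tilde\varphi}$ is not small in the model at $\varphi$, and $|\varphi^{-1}\tilde\varphi|\leqslant R$. By Lemma~\ref{scatter:lem}(1) the two copies come from the same element of $\Gamma_g$, and its centre determines the vertex. This proves (2).

By (S1), for large $R$ and small $\varepsilon$ each chart recorded at $\varphi$ lies in the interior of the union of the tiles within distance $R/2$ of $\varphi$, and the images of $\Delta_{1/2}$ cover every tile. So two charts which meet, or a chart and a circle which meet, belong to one local model. In particular a chart misses its $\Psi$--translates, by our choice of $Z$. In the model a chart is contained in $\psi h_j\Delta_{3/2}$. The set $T$ is then provided by (S2) and Lemma~\ref{label:lem}(3). If an active circle $g_1^{-1}\gamma v_i$ meets this chart, then $(g\psi h_j)^{-1}\gamma v_i$ is bounded independently of $\Phi$, by (S3) and the compactness of $W$. The set $\calC$ is then provided by (H3) and Lemma~\ref{label:lem}(2).
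\end{proof}

\subsection{Cutting out the piece}

The planes of $\mathcal L$ cut $\HH^3$ into convex chambers, each of the form $Q(\calS)$ for a pattern $\calS$. For one chamber in each $\Psi$--orbit, apply Lemma~\ref{greedy:lem} to $\calS$, its stabilizer, and the recorded charts which meet its ideal boundary. Then subdivide the resulting gaps, using for each element of $F(T,\calC)$ one fixed subdivision given by Proposition~\ref{standard:prop}. Extend these choices equivariantly.

There are at most $M|Z|$ orbits of charts, and each chart meets the ideal boundaries of a bounded number of chambers. So we end up with at most $C_1M|Z|$ orbits of gaps, all with types in $F$, where $C_1$ does not depend on $\Phi$. We call them the \emph{final gaps}, and denote by $\beta$ the sum of one gap from each orbit. By \eqref{count:eq}, a suitable choice of $\Phi$ gives $C_1M|Z|\leqslant\eta N$.

From each chamber remove the half-spaces of its new discs and the ends of its final gaps, and divide the disjoint union of the results by $\Psi$. Since $(\HH^3\cup\Omega')/\Psi$ is compact, we get a piece with boundary $\beta$.

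By Lemma~\ref{periodic:lem}(2), the core of a recorded copy lies in a chamber whose pattern contains the copy. Every other disc of the enlarged pattern of this chamber meets a face of the copy, and every final gap of the chamber is properly contained in such a face. By Lemma~\ref{nest:lem}, the corresponding closed half-spaces and closed ends miss the core. So our piece contains $N$ disjoint copies of the core of $\calP$, away from its walls. Removing their interiors leaves a piece with boundary $\beta-N\,\partial\calP$. The next lemma completes the proof of Proposition~\ref{approx:prop}.

\begin{lemma}
We have $\beta\in\calR(\calN)$.
\end{lemma}

\begin{proof}
By a \emph{hole} we mean the part of a new disc lying in the ideal boundary of its own chamber. A hole is either a whole disc or a half-disc resting on one circle of $\mathcal L$. The holes and the final gaps cover $\Omega'$ in a locally finite way.

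Let $X$ be a tile or the common curve of two tiles. Let $\mathcal D(X)$ consist of the circles of $\mathcal L$ and the holes which either meet $X$ or bound a final gap meeting $X$, together with the circles on which these holes rest. Cut the whole sphere along the circles of this finite set and delete its holes. We obtain finitely many regions. They are the faces of finitely many finite patterns, one for each chamber of the planes of $\mathcal D(X)$. (Two holes which come from different chambers of $\mathcal L$ but lie in the same chamber of $\mathcal D(X)$ are disjoint, and so are their discs, as in Subsection~\ref{subdiv:subsec}.) By Lemma~\ref{class:lem} the classes of these regions sum to zero. The regions which meet $X$ are exactly the final gaps which meet $X$.

Let $J$ be a boundary curve of a tile $X$, and let $O$ be the component of $\widehat\C\setminus X$ bounded by $J$. Clearly $\mathcal D(J)\subset\mathcal D(X)$. Suppose an element of $\mathcal D(X)$ meets $\overline O$. Together with the gap or hole, or both, which put it in $\mathcal D(X)$, it forms a connected set meeting $X$. This set meets $J$, so the element belongs to $\mathcal D(J)$. Therefore $\mathcal D(X)$ and $\mathcal D(J)$ have the same regions inside $O$. Let $b(X,J)$ be the sum of their classes. For a tile $X$, and for the common curve $J$ of tiles $X$ and $X'$, we have
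\[
\sum_{U\cap X\neq\emptyset}[U]+\sum_{J\subset\partial X}b(X,J)=0,\qquad
\sum_{U\cap J\neq\emptyset}[U]+b(X,J)+b(X',J)=0,
\]
where $U$ ranges over the final gaps.

Sum the first identity over the $\Psi$--orbits of tiles, and subtract the sum of the second over the orbits of curves. The terms $b(X,J)$ cancel. The tiles and curves met by a given gap are the vertices and edges of a finite tree, so each orbit of gaps is counted exactly once. Hence $\beta$ vanishes in $A/\calR(\calN)$.
\end{proof}

\subsection{Removing the error}

\begin{proof}[Proof of Theorem~\ref{inverse:teo}]
The intersection of $\calR(\calN)$ with the span of $F$ is finite-dimensional. So it is contained in the span $A_0$ of $\partial\calP_1,\ldots,\partial\calP_t$, for some polyhedral patterns $\calP_j$ with circles in $\calN$ and $\calP_1=\calP$. Consider the convex cone in $A_0\otimes\R$ generated by the boundaries of pieces which belong to $A_0$.

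This cone contains every $\partial\calP_j$. Applying Proposition~\ref{approx:prop} to $\calP_j$ and dividing by $N$, we see that its closure contains $-\partial\calP_j$. A dense convex subset of a finite-dimensional space is the whole space. So $-\partial\calP$ is a non-negative combination of boundaries of pieces. By Carath\'eodory's theorem we may take these boundaries linearly independent, and then the coefficients are rational. We clear denominators and take a disjoint union.
\end{proof}

From now on $\calR$ denotes the space $\calR(\calN)$ for the set $\calN$ of \emph{all} anisotropic circles, and classes are taken in $A/\calR$.

\begin{cor}\label{uniform:cor}
For every finite set $F_0$ of types there is an integer $N_0\geqslant1$ such that, if $\beta\in\calR$ is an integer combination of elements of $F_0$, then $-N_0\beta$ is the boundary of a piece.
\end{cor}

\begin{proof}
By Theorem~\ref{inverse:teo}, every element of $\calR$ has a positive multiple which is the boundary of a piece. The elements $\beta$ in the statement form a finitely generated group. Take a multiple which works for a finite symmetric generating set.
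\end{proof}

\section{Cusp shapes and Dehn filling}\label{cusps:sec}

A cusp of an oriented hyperbolic $3$--manifold has \emph{shape} $\tau$ if its oriented horospherical section is similar to $\C/(\Z+\tau\Z)$.

\begin{teo}\label{main:teo}
Let $s\geqslant1$ and let $\tau_1,\ldots,\tau_s$ be complex numbers with positive imaginary part. The following are equivalent:
\begin{enumerate}
\item every $\tau_j$ is algebraic;
\item some connected oriented complete finite-volume hyperbolic $3$--manifold without boundary has exactly $s$ cusps, of shapes $\tau_1,\ldots,\tau_s$;
\item some connected oriented complete finite-volume hyperbolic $3$--manifold with compact non-empty geodesic boundary has exactly $s$ cusps, of shapes $\tau_1,\ldots,\tau_s$.
\end{enumerate}
\end{teo}

Cusp shapes belong to the invariant trace field, which is a number field~\cite{NR}. So (2) implies (1), and by doubling (3) implies (1). For the converse we choose the field $k$ to contain the real and imaginary parts of all the $\tau_j$.

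Two difficulties remain. Corollary~\ref{uniform:cor} only closes up a large multiple of a given boundary, and unfolding the mirrors would produce as many cusps of shape $-\overline\tau$ as of shape $\tau$. We deal with the first by arranging many copies of a block around one cusp. We deal with the second by giving the mirror images a different circumference.

\subsection{Belts and ladders}

By weak approximation there is $r\in k$ close to $1/8$ such that neither $r$ nor $1/4-r$ is a norm from $K$. The discs of radius $\sqrt r$ centred at the points of $\Z$ and those of radius $\sqrt{1/4-r}$ centred at the points of $\Z+1/2$ form a bi-infinite anisotropic chain. It is symmetric under $z\mapsto-\overline z$.

A \emph{belt} of \emph{step} $\delta\in\Q_{>0}$ \emph{based at} $w\in K$ is the image of this chain under $z\mapsto\delta z+w$, with a periodic colouring. Its \emph{axis} is the line $w+\R$. A \emph{rung} between two disjoint belts consists of the intermediate discs, at least two, of an anisotropic chain joining a disc of one belt to a disc of the other. It must meet no other disc of the belts. A \emph{ladder} is a horizontally periodic pattern made of finitely many disjoint belts and of disjoint rungs between consecutive belts, such that the faces between the belts are gaps.

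\begin{lemma}\label{ladder:lem}
Suppose the lowest and highest belts of a ladder are $\calB$ and $\calB+w$, colours included, and that $\operatorname{Im}w$ is at least four times the step of $\calB$. Then the sum of the gaps in one period of the coloured ladder belongs to $\calR$.
\end{lemma}

\begin{proof}
We may replace the period $L$ by a large multiple. Let $\calB_1$ lie below $\calB_2$, both being $L$--periodic belts. Take a rung between them which is disjoint from its translates by $L\Z$. Let $c(\calB_1,\calB_2)$ be the class of the region between two consecutive translates.

Two rungs which are disjoint in the cylinder $\C/L\Z$ give the same class, by additivity. Any two arcs crossing an annulus are joined by a sequence of consecutively disjoint arcs. So by Lemma~\ref{ample:lem} the class does not depend on the rung. If $\calB_3$ lies above $\calB_2$, choosing two rungs which end on the same disc of $\calB_2$ gives
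\[
c(\calB_1,\calB_3)=c(\calB_1,\calB_2)+c(\calB_2,\calB_3).
\]
In particular, the class of the sum in the statement is $c_0=c(\calB,\calB+w)$.

Assume $\calB$ is based at $0$, and let $\calB'=\frac12\calB+\frac w4$. The belts $\calB$, $\calB'$, $\calB'+\frac w2$, $\calB+w$, $\calB'+w$ are disjoint and come in this order. Additivity and invariance under translations give
\[
c_0=c(\calB',\calB'+w)=2\,c(\calB',\calB'+w/2).
\]
The strip between $\calB'$ and $\calB'+w/2$ is a half-size copy of the strip between $\calB$ and $\calB+w$, and a length $L$ of it contains two periods. So $c(\calB',\calB'+w/2)=2c_0$. Thus $c_0=4c_0$ and $c_0=0$.
\end{proof}

\subsection{Blocks}

Consider a ladder whose colours lie in a subgroup $E_0$ of $E$, and whose underlying family of discs is invariant under $z\mapsto z+L$. Let $\mu$ be a sign-preserving affine bijection of $E_0$, with linear part $\mu_0$. Suppose that the colour of $D+L$ is always the image under $\mu_0$ of the colour of $D$.

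The vertical plane over the axis of a belt is orthogonal to the mirrors of that belt and misses all the others. It also misses the closed end of each gap $U$. Indeed, the proof of Lemma~\ref{nest:lem}(2) shows that $\Omega(U)$ is properly contained in a half-plane bounded by the axis.

Let $Q_0$ be the part of the polyhedron of the ladder between the vertical planes of its extreme belts, with the ends of the gaps removed. It is connected, because walls are. The \emph{block} with \emph{length} $L$ and \emph{monodromy} $\mu$ is the quotient of $Q_0\times E_0$ by
\[
(p,y)\sim(p,y+c)\quad\text{for $p$ on a mirror of colour $c$},\qquad (p,y)\sim(p+L,\mu(y)).
\]
We orient the sheet $Q_0\times\{y\}$ according to $\sgn(y)$. Each belt gives a possibly disconnected totally geodesic \emph{belt surface} of finite area in the block. The block is bounded by its two extreme belt surfaces and by compact walls.

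Each cycle of $\mu$ contributes a flat annulus to a high horospherical section of the block, and we call this annulus a \emph{strand}. A cycle of length $n$ gives a strand of circumference $nL$. Choose $y$ in the cycle, and mark the points of the sheet $y$ above the base points of the belts. Suppose the extreme belts are based at $0$ and $w$. Rescale the strand to have circumference $1$, using the coordinate $-\overline z$ if $\sgn(y)=-1$. The vector joining its extreme marked points is then
\[
\frac{w}{nL}\quad\text{if }\sgn(y)=1,\qquad\qquad -\frac{\overline w}{nL}\quad\text{if }\sgn(y)=-1.
\]
We call this number the \emph{modulus} of the strand.

Suppose blocks are glued by isometries of belt surfaces, upper side to lower side, respecting orientations and marked points. Such isometries match closed horocycles of equal length. So a cyclic sequence of strands forms a complete cusp, and its shape is the sum of their moduli.

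\subsection{Building one cusp}

Let $\tau$ be one of the $\tau_j$. Write
\[
\tau=3x+45\,it,\qquad w=x+it,\qquad x,t\in k.
\]
Fix $\delta\leqslant\min(t/20,1/8)$ with $1/\delta$ an even integer, and let $L$ be a positive multiple of $32$. We use three kinds of blocks. In each of them we choose a family of rungs invariant under $z\mapsto z+1$ and independent of $L$. We colour the rungs in one length of the block with colours in $E_0$, and extend the colouring by $\mu_0$.

\smallskip
\emph{The block $X_1$.} Here $E_0=\langle e_1,e_2,e_3\rangle$ and the length is $L$. The monodromy is the linear involution which fixes the elements of sign $1$ and adds $e_1+e_3$ to those of sign $-1$. There are two belts of step $\delta$, based at $0$ and $w$. Starting from the base point, each is coloured alternately $e_1,e_2$ for a length $L$, then alternately $e_3,\,e_1+e_2+e_3$ for a length $L$, and so on. We call such a belt \emph{twisted}.

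There are four positive strands of circumference $L$ and two negative strands of circumference $2L$. The sum of their moduli is
\[
\frac{4w-\overline w}{L}=\frac{3x+5\,it}{L}.
\]

\emph{The block $X_2$.} Here $E_0=\langle e_1,\ldots,e_5\rangle$ and the length is $L$. The monodromy is the linear extension of the previous one which fixes $e_4$ and $e_5$. There are three belts of step $\delta$: twisted ones based at $0$ and $it$, and a middle one based at $it/2$ and coloured alternately $e_4,e_5$. There are $16$ strands of circumference $L$ and $8$ of circumference $2L$, with total modulus $20\,it/L$.

Each extreme belt surface consists of four copies of the belt surface of $X_1$, indexed by $\langle e_4,e_5\rangle$. The middle belt surface has six components, one for each cycle of the monodromy on $\langle e_1,e_2,e_3\rangle$. Each component meets four strands of a common circumference $L'$. We have $L'=L$ for four components and $L'=2L$ for the other two.

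\smallskip
\emph{The blocks $X_3(L')$, for $L'=L$ and $L'=2L$.} Here $E_0=\langle e_4,e_5,e_6\rangle$, the length is $L'/2$, and $\mu(y)=y+e_4+e_6$. The extreme belts have step $\delta$, are based at $0$ and $it$, and are coloured alternately $e_4,e_5$. The middle belt has step $\delta L'/L$, is based at $it/2$, and is coloured alternately $e_4,e_6$. There are four strands of circumference $L'$, which we mark on the sheets $y\in\langle e_4,e_5\rangle$. Their total modulus is $4\,it/L'$.

Each extreme belt surface is a copy of a component of circumference $L'$ of the middle surface of $X_2$. The identification respects marked points, and it respects orientations after adding $e_4$ to the labels if necessary.

The middle belt surface of $X_3(L')$ has two components, corresponding to the cosets of $\langle e_4,e_6\rangle$, and each has two cusps. Adding $e_4+e_5$ to the labels identifies the two components. Dilation by $2$ identifies those for $L'=L$ with those for $L'=2L$. So they are all copies of one oriented marked surface $\Sigma$. Reflecting the belt about its base point and adding $e_4$ to the labels defines an isometry $\iota$ of $\Sigma$. It preserves the orientation and exchanges the two cusps, together with their marked points.

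\smallskip
We now assemble the blocks. Glue the top of $X_2$ to its bottom by the translation $z\mapsto z-it$, keeping the labels. In the one copy of the belt surface of $X_1$ indexed by $0\in\langle e_4,e_5\rangle$, insert the block $X_1$. Next cut along each of the six components of the middle surface of $X_2$ and insert the corresponding block $X_3(L')$. The resulting space has $24$ cusps, and the sum of their shapes is
\[
\frac{3x+5\,it}{L}+\frac{20\,it}{L}+4\cdot\frac{4\,it}{L}+2\cdot\frac{4\,it}{2L}=\frac{\tau}{L}.
\]
It contains $12$ disjoint copies of $\Sigma$, and the section of each cusp meets their union in exactly one closed horocycle.

Take $L$ copies of this space and cut along all the $12L$ copies of $\Sigma$. Glue the lower side of the $j^{\rm th}$ cut to the upper side of the $(j+1)^{\rm th}$, cyclically. Use the identity of $\Sigma$ in all gluings but one, and $\iota$ in the remaining one. The $24L$ cusp sections are cut into annuli, and these are joined in a single cycle. We obtain a space $X(\tau)$ with exactly one cusp, of shape $\tau$. It is connected, because each of its sheets reaches the cusp.

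\begin{lemma}\label{walls:lem}
The walls of $X(\tau)$ form $L/16$ copies of the unfolded walls of a finite collection of gaps. The sum $\beta$ of this collection lies in $\calR$, and its types belong to a finite set independent of $L$.
\end{lemma}

\begin{proof}
A gap $U$ in one length of a block contributes the unfolding of its wall by the group $E_0$. The unfolding by $E$ consists of $[E:E_0]$ copies of this, with the same orientation, since each coset of $E_0$ contains an element of sign $1$. In $X_1$ and $X_2$ the colouring has period $2L$, and $\mu$ identifies the contributions of $U$ and $U+L$. So the walls of $16$ copies of $X_1$, of $4$ copies of $X_2$, or of $8$ copies of $X_3(L')$ are the unfolded walls of the gaps in one period of the corresponding coloured ladder. These gaps sum to an element of $\calR$ by Lemma~\ref{ladder:lem}. Finally, the uncoloured ladders do not depend on $L$ and there are finitely many colours.
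\end{proof}

\subsection{Closing up}

\begin{proof}[End of the proof of Theorem~\ref{main:teo}]
We first make a small change which will keep the $s$ cusps in one component. Fix a gap $U_0$ with anisotropic circles and colours in $\langle e_4,e_5,e_6\rangle$. Inside one gap of each block $X_3$, place two small images of the necklace of $U_0$ under $\PGL_2(K)$, one enclosing a copy of $U_0$ and the other a copy of $U_0^*$. Subdivide the rest of that gap into gaps, with colours in the same subgroup. We fix one such subdivision for each of the finitely many coloured gaps concerned. This does not affect the belt surfaces or the strands, and Lemma~\ref{walls:lem} remains true.

Let $F_0$ contain the types which occur for all the $\tau_j$ and all $L$. Let $N_0$ be given by Corollary~\ref{uniform:cor}, and choose $L=32N_0$. Let $\beta_j$ be the element of Lemma~\ref{walls:lem} for $X(\tau_j)$, and let $P$ be a piece with boundary $-N_0(\beta_1+\cdots+\beta_s)$. Take the spaces $X(\tau_1),\ldots,X(\tau_s)$ and two copies of the unfolding of $P$. The types of their unfolded walls sum to zero, and each occurs an even number of times.

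By Remark~\ref{glue:rem} we can glue the unfolded walls in opposite pairs. We begin by pairing a wall of type $U_0$ of $X(\tau_j)$ with a wall of type $U_0^*$ of $X(\tau_{j+1})$, for each $j<s$. The result is an oriented hyperbolic manifold without boundary, compact outside $s$ complete cusps of shapes $\tau_1,\ldots,\tau_s$. All these cusps lie in one component, and this proves (2).

All our identifications preserve the colour $e_5$, and two mirrors of the same colour never cross. So the mirrors of colour $e_5$ form a non-empty closed embedded totally geodesic surface. Cutting along it does not cut any sheet, so the $s$ cusps remain in one component. This component has compact non-empty geodesic boundary, and (3) follows.
\end{proof}

\subsection{Cusp fields and volumes of Dehn fillings}

The \emph{cusp field} of a one-cusped manifold is the field generated by its cusp shape. Every non-real number field in $\C$ has a primitive element in the upper half-plane, so we obtain:

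\begin{cor}
A subfield of $\C$ is the cusp field of an orientable one-cusped hyperbolic $3$--manifold if and only if it is a non-real number field.
\end{cor}

Theorem~\ref{main:teo} also shows that the subspaces of $\C^{2s}$ which occur as tangent spaces to the Dehn filling deformation of an $s$--cusped manifold at the complete structure are exactly those given by $dv_j=\tau_j\,du_j$, with all $\tau_j$ algebraic and in the upper half-plane.

For a one-cusped manifold $N$ of shape $\tau$, Neumann and Zagier~\cite{NZ} proved that the volume of the $(p,q)$--filling is
\[
\vol(N)-\frac{\pi^2}{Q_N(p,q)}+O\Big(\frac1{p^4+q^4}\Big),\qquad Q_N(p,q)=\frac{|p+q\tau|^2}{\operatorname{Im}\tau}.
\]

\begin{cor}
A positive definite real binary quadratic form of determinant $1$ equals $Q_N$ for some orientable one-cusped hyperbolic $3$--manifold $N$, and some basis of its cusp, if and only if its coefficients are algebraic.
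\end{cor}

\begin{rem}
The cusp field is in general a proper subfield of the invariant trace field, which we do not determine. So our results do not settle the realization conjecture of~\cite{Neu}. They also give no bound on the volume, and say nothing about which shapes occur for knots in $S^3$.
\end{rem}

\appendix

\section{Schottky groups}

\subsection{Schottky groups with thick convex core}

\begin{prop}\label{thick:prop}
For every $\eta>0$ there are a Schottky group $\Phi<\SL_2(\C)$ and elements $h_1,\ldots,h_M$ satisfying (S1), (S2) and (S3), with $M\leqslant\eta\vol(\calK/\Phi)$.
\end{prop}

\begin{proof}
There are hyperbolic two-bridge links of arbitrarily large volume~\cite{Lac}. Add a crossing circle around the first twist region of the standard alternating diagram. The new link is hyperbolic~\cite{Ada2} and has larger volume~\cite{Thu}. The twice-punctured disc bounded by the circle is totally geodesic~\cite{Ada1}. Cutting along it leaves the complement of a rational tangle. This is a genus two handlebody with totally geodesic boundary and three annular cusps.

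Double it along the boundary. Perform orbifold Dehn filling, with cone angle $2\pi/n$, along the three slopes obtained by doubling arcs across the annuli~\cite{Thu}. For large $n$ the filling is hyperbolic, its volume is close to that of the double, and its singular geodesics are short. By rigidity the reflection persists. One half is a compact hyperbolic handlebody with convex boundary. The boundary is totally geodesic except along three short closed geodesics, where the interior angle is $\pi/n$.

This half is the convex core $\calK/\Phi$ of a Schottky group, which we lift to $\SL_2(\C)$. Its boundary has area $4\pi$ and bounded total bending. So the shell of points at distance between $0$ and $2$ from the core has bounded volume, while $\vol(\calK/\Phi)$ is arbitrarily large. Passing to a subgroup of finite index does not change the ratio of these volumes, so we may assume that the injectivity radius is greater than $1$.

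On the surface at distance $1$ from $\calK/\Phi$ choose a maximal $\delta_0$--separated set, where $\delta_0$ is a small universal constant. Its cardinality $M$ is at most a universal multiple of the volume of the shell. For a lift $p_j$ of each of its points, choose $h_j$ so that $h_jo=p_j$ and the outward normal ray at $p_j$ ends at $h_j(0)$. Then $\calK$ misses the open half-space over $h_j\Delta_e$, so $h_j\Delta_2\subset\Omega$.

Every point of $\Omega$ is the endpoint of a normal ray. The projection onto $\calK$ is $1$--Lipschitz, so the normal ray at a point $\delta_0$--close to $p_j$ ends in $h_j\Delta_{1/3}$. This gives (S1).

A ray which starts within distance $\rho$ of $\calK$ and ends in $h_j\Delta_{3/2}$ starts within distance $\rho$ of the complement of the half-space over $h_j\Delta_2$. So it passes at a distance from $p_j$ bounded in terms of $\rho$. This gives (S3). In the situation of (S2), consider the rays from $p_i$ and $\varphi p_j$ to a common point of the two discs. Each passes near the origin of the other, so the two origins are at bounded distance.
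\end{proof}

\subsection{Periodic approximation}

The following is a form of Bowen's argument in~\cite[Section~2]{Bow}.

\begin{prop}\label{periodic:prop}
Let a free group $\Phi$ with finite basis $S$ act on the right on a probability space, preserving the measure. Suppose each point has a state, given by a measurable function with finitely many values. For every $R$ there is a finite right $\Phi$--set $Z$ whose points carry states, such that:
\begin{enumerate}
\item for each $z\in Z$ there is a point $g$ such that $z\psi$ and $g\psi$ have the same state whenever $|\psi|\leqslant R$;
\item $z\psi\neq z$ whenever $0<|\psi|\leqslant R$;
\item the frequency of each state in $Z$ is at least half its probability.
\end{enumerate}
\end{prop}

\begin{proof}
Call \emph{$R$--state} of $g$ the list of the states of the points $g\psi$ with $|\psi|\leqslant R$. Let $p(\alpha)$ be the probability of the $R$--state $\alpha$. For $a\in S$, let $p(\alpha,a,\beta)$ be the probability that $g$ and $ga$ have $R$--states $\alpha$ and $\beta$. These numbers satisfy
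\[
\sum_\beta p(\alpha,a,\beta)=p(\alpha)=\sum_\beta p(\beta,a,\alpha).
\]
The system has integer coefficients, so it has a nearby rational solution with the same support. Clear denominators to get an integral solution $n$.

Take a set with $n(\alpha)$ points labelled $\alpha$, for each $\alpha$. Let $a\in S$ act by a permutation sending exactly $n(\alpha,a,\beta)$ points labelled $\alpha$ to points labelled $\beta$. Give each point the state which its label assigns to the identity. The labels of adjacent points agree wherever both are defined, so induction along a reduced word gives (1). Condition (3) holds if the rational solution is close enough. To get (2), take the product with a finite quotient of $\Phi$ into which the ball of radius $R$ injects.
\end{proof}

\end{document}
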